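\documentclass[11pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{idea}{Idea}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The converse of the weak null conjecture]{\large The converse of the weak null conjecture\\ \small Small data blow-up without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak null condition asks that the reduced system of a wave equation at null infinity have global solutions. It is usually studied as a possible sufficient condition for small data global existence. We study its necessity, for semilinear systems in $\R^{3+1}$ with any number of components and no sign or symmetry assumption. If the reduced ODE has a solution which blows up at the Riccati rate, then the vacuum is unstable, whatever the null forms, undifferentiated terms and higher order terms are. Every quadratic system outside an algebraic hypersurface has arbitrarily small compactly supported data that blow up in finite time. For holomorphic non-linearities no hypothesis on the rate is needed: small data global existence implies the weak null condition, and stability implies Keir's growth bound as well. A scalar example shows that the first of these two implications fails for real fields.
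\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper is about small solutions of the semilinear system
\begin{equation}\label{eq}
\Box\phi:=(\partial_t^2-\Delta)\phi=F(\phi,\dd\phi),\qquad \phi:\R^{3+1}\to\R^m,
\end{equation}
where $F$ is smooth and vanishes to second order at the origin. Let $F_2$ be the quadratic part of $F$, and put $r=\abs x$, $\omega=x/r$, $u=(t-r)/2$, $v=(t+r)/2$. Substituting $\phi=\Psi(s,u,\omega)/r$ with $s=\log v$ and keeping the leading terms at null infinity gives H\"ormander's \emph{reduced system} \cite{Hor97}
\begin{equation}\label{red}
\partial_s\partial_u\Psi=F_2(\Psi,\partial_u\Psi\,\dd u),\qquad \dd u=\tfrac12(1,-\omega).
\end{equation}
For a covector $\ell$ and $y\in\R^m$ write $B_\ell(y)=F_2(0,y\otimes\ell)$, and write $B_\omega$ for $B_\ell$ with $\ell=\frac12(1,-\omega)$. If $F_2$ contains only differentiated fields, then \eqref{red} is the \emph{reduced ODE}
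\begin{equation}\label{ode}
\partial_sV=B_\omega(V),\qquad V=\partial_u\Psi .
\end{equation}
In general \eqref{ode} is the principal part of \eqref{red}.

\begin{definition}\label{def}
(a) The \emph{weak null condition} holds if \eqref{red} has a solution for all $s\ge0$, for every smooth initial value that vanishes for large negative $u$. Solutions are required to vanish there too. By the scaling $c\Psi(cs,u,\omega)$, restricting to small initial values makes no difference.

(b) The system \eqref{eq} has \emph{small data global existence} if for every ball there are $N$ and $\epsilon_0>0$ such that all smooth data supported in the ball, with $C^N$ norm at most $\epsilon_0$, give smooth solutions for all $t\geq0$.

(c) The vacuum is \emph{stable} if, for every $c>0$, the numbers $N,\epsilon_0$ can be chosen so that these solutions also satisfy $\abs\phi+\abs{\dd\phi}\le c$.
\end{definition}

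The condition goes back to Lindblad and Rodnianski \cite{LR03}, and (a) is the form used in \cite{Kad23}. Keir's version \cite{Kei18} also asks that initial values of size $\epsilon$ give
\begin{equation}\label{growth}
\abs{\partial_u\Psi(s)}\le C\epsilon\, e^{C\epsilon s}.
\end{equation}

A criterion of this kind makes two predictions. The first is the weak null conjecture: if the reduced system behaves well, so does \eqref{eq}. There are positive results for many classes of systems \cite{Ali06,KMS15,Kei18,Kei19}, and Kadar \cite{Kad23} found counterexamples in which undifferentiated terms act at timelike infinity. The second prediction is the converse: if the reduced system blows up, then so should \eqref{eq}. This is our subject.

The classical theory \cite{Joh87,Hor97} does not give the converse. It approximates $\phi$ for as long as the reduced solution is bounded. During that time $\dd\phi$ has size $\epsilon/r$, and $r$ reaches $e^{c/\epsilon}$. An exponentially large factor therefore remains to be gained, and it must be gained near a singularity, where the discarded null forms are as singular as the terms that were kept.

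\begin{idea}
We use two independent arguments. For real fields, we foliate a small cone below the predicted singularity by the level sets of $\epsilon\log v+u$. On these slices \eqref{eq} is a symmetric hyperbolic system which differs from \eqref{ode} by a \emph{regular} perturbation, up to a damping term. Only finitely many modes are unstable, and they can be controlled from the initial data. For complex fields, we place the data on a shell of radius $1/\mu$ and let $\mu$ be complex. Positive $\mu$ give true solutions and $\mu=0$ gives the reduced system. The two constants theorem carries convergence of the perturbation series from the former to the latter.
\end{idea}

\subsection{Known mechanisms for blow-up}
John \cite{Joh81} proved that all non-trivial compactly supported solutions of $\Box\phi=(\partial_t\phi)^2$ blow up; see also Sideris \cite{Sid83}. These proofs, like those for the systems in \cite{Kad23}, derive a differential inequality from the sign of the non-linearity. Kadar \cite[Section 1.3]{Kad23} points out how much structure this requires. It is available for a system that has a positive component or contains John's equation exactly, as in \cite[Remark 2.1]{KMS15}. Adding null forms destroys it in general.

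For quasilinear equations there is a second mechanism, shock formation \cite{Ali99,Chr07,KWYY26}, which has no semilinear counterpart. Singularities of ODE type and self-similar singularities have been constructed for particular scalar equations with derivative non-linearities \cite{Spe20,GLM25,Gou25,LiR25,dPGM26}. These works do not treat the small data problem for \eqref{eq}; see the discussion in \cite[Section 1.1]{Yu22}. We know of no earlier result that passes from blow-up of \eqref{red} to blow-up of \eqref{eq} for a general class of semilinear systems.

\subsection{Main results}

\begin{main}[Instability]\label{A}
Suppose that for some $\omega$ the ODE \eqref{ode} has an unbounded solution on a finite interval $[0,S)$ with $\abs{V(s)}\le C/(S-s)$. Then the vacuum is unstable. More precisely, there are $c>0$, a compact set $\mathcal K$ of $C^\infty$ data supported in the unit ball, and a sequence $\epsilon_j\to0$ with the following property. For some data in $\epsilon_j\mathcal K$, the solution reaches $\abs\phi+\abs{\dd\phi}\ge c$ before time $\exp(2/\epsilon_j)$.
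\end{main}

\begin{main}[Blow-up]\label{B}
Let $F=F_2$. Suppose that for some $\omega$ one of the following holds:
\begin{enumerate}
\item[(i)] $B_\omega(y)\ne0$ for all $y\in\R^m\setminus\{0\}$;
\item[(ii)] $B_\omega(y)=y$ for some $y\ne0$, and $1$ is not an eigenvalue of $B_\omega'(y)$.
\end{enumerate}
Then there are $\mathcal K$ and $\epsilon_j$ as above such that, for some data in $\epsilon_j\mathcal K$, the solution blows up before time $\exp(2/\epsilon_j)$. Condition (i) holds for all $F_2$ outside an algebraic hypersurface.
\end{main}

\begin{main}[Holomorphic systems]\label{C}
Let $\phi$ take values in $\CC^m$ and let $F$ be entire, for instance any polynomial.
\begin{enumerate}
\item[(i)] Small data global existence implies the weak null condition.
\item[(ii)] If the vacuum is stable, then \eqref{growth} holds as well, uniformly in $\omega$ and on bounded intervals of $u$. Here $\epsilon$ is a $C^N$ norm of the initial value. If $F_2$ contains only differentiated fields, one can take $\epsilon=\abs{V(0)}$.
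\end{enumerate}
\end{main}

\begin{remark}[The rate]
No solution of \eqref{ode} blows up more slowly than $(S-s)^{-1}$. Theorem \ref{A} covers the solutions $y/(S-s)$ with $B_\omega(y)=y$, and also solutions at this rate whose direction moves periodically or chaotically. A non-zero $B_\omega$ that is the gradient of a cubic form always has a non-zero fixed point, found by maximising the form on the sphere. Hence, for $F=F(\dd\phi)$ with all $B_\omega$ gradients, the classical null condition \cite{Kla86,Chr86} is necessary as well as sufficient for stability.
\end{remark}

\begin{remark}[No positivity]
Theorem \ref{B} applies to
\[
\Box\phi_1=(\partial_t\phi_1)^2-(\partial_t\phi_2)^2+Q_1,\qquad
\Box\phi_2=2\,\partial_t\phi_1\partial_t\phi_2+Q_2
\]
with arbitrary null forms $Q_1,Q_2$. Here $B_\omega$ maps onto $\R^2$, so no linear combination of the right hand sides has a sign. The proof also gives the profile of the singularity, see \eqref{profile}.
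\end{remark}

\begin{remark}[Limitations]
The data in Theorems \ref{A} and \ref{B} are specially chosen, and we make no claim about all data. Real systems whose reduced system blows up only at faster rates are not covered. Some restriction is needed for real fields: Section \ref{examples} gives a real quadratic equation which violates the weak null condition and has small data global existence.
\end{remark}

\subsubsection*{Notation and coordinates}
We write $A\lesssim B$ or $A=O(B)$ for $\abs A\le CB$. The null derivatives are $\partial_u=\partial_t-\partial_r$ and $\partial_v=\partial_t+\partial_r$. With $\Omega=\omega\times\nabla_\omega$, the Laplacian and gradient of the unit sphere are $\slashed\Delta=\sum_j\Omega_j^2$ and $\slashed\nabla=-\omega\times\Omega$. Finally, $If=\int_{-\infty}^uf\,\dd u'$.

We use the standard local theory without comment. Smooth solutions are unique in domains of dependence, depend continuously on the data, and continue as long as $\phi$ and $\dd\phi$ are bounded. For entire $F$ the dependence on the data is holomorphic, since this is true of the Picard iterates.

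\subsubsection*{Outlook}
Section \ref{scri} rewrites the equation near null infinity, and Section \ref{tech} collects the technical lemmas. Theorems \ref{A} and \ref{B} are proved in Section \ref{real}, and Theorem \ref{C} in Section \ref{complex}. Section \ref{examples} contains two examples.

\section{The equation near null infinity}\label{scri}

Put $\tilde F(\zeta;X)=\zeta^{-2}F(\zeta X)$. By Taylor's formula this is smooth across $\zeta=0$, and it is entire if $F$ is. Moreover
\[
\tilde F(0;X)=F_2(X),\qquad \rho^2\tilde F(\zeta;X)=\tilde F(\zeta/\rho;\rho X).
\]
For $\psi=r\phi$ we have
\[
r\,\dd\phi=D\psi:=\partial_u\psi\,\dd u+\partial_v\psi\,\dd v+r^{-1}(\slashed\nabla\psi-\psi\,\dd r),
\]
where $\dd v=\frac12(1,\omega)$ and $\dd r=(0,\omega)$. For $r>0$, equation \eqref{eq} is equivalent to
\begin{equation}\label{master}
v\partial_v\partial_u\psi=\frac v{r^2}\slashed\Delta\psi+\frac vr\,\tilde F\Big(\frac1r;\psi,D\psi\Big).
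\end{equation}

For real systems we also rescale. Given $0<\epsilon\le\lambda<1$, define $\Psi$, $\sigma$ and $R$ by
\begin{equation}\label{scaling}
\phi\big(\lambda(t-4),\lambda x\big)=\frac\epsilon r\Psi(t,x),\qquad \sigma=\epsilon\log v,\qquad R=e^{1/\epsilon}.
\end{equation}
The data are now posed at $t=4$. At corresponding points $(\phi,\dd\phi)=\frac{\epsilon}{\lambda r}(\lambda\Psi,D\Psi)$, and $\partial_v=\frac\epsilon v\partial_\sigma$. The equation becomes
\begin{equation}\label{scaled}
\partial_\sigma\partial_u\Psi=\frac v{\epsilon r^2}\slashed\Delta\Psi+\frac vr\,\tilde F\Big(\frac\epsilon{\lambda r};\lambda\Psi,D\Psi\Big).
\end{equation}
The parameter $\lambda$ makes the undifferentiated terms small.

\section{Technical lemmas}\label{tech}

\subsection{Approximation by the reduced ODE}
The first lemma is a local form of the approximation of John and H\"ormander \cite{Joh87,Hor97}. Set
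\[
\mathcal R=\{(\sigma,u):\ \sigma\ge0,\ u\le\tfrac18,\ \sigma+u\le\tfrac34\},\qquad
\mathcal D=\{t\ge4,\ (\sigma,u)\in\mathcal R\}.
\]

\begin{lemma}\label{approx}
Fix $k$ and $l$. Let $V_0\in C^\infty(\R\times S^2)$ vanish for $u\le-1$ and contain only spherical harmonics of degree at most $l$. Assume that the solution of $\partial_\sigma V=B_\omega(V)$, $V|_{\sigma=0}=V_0$, exists on $\mathcal R\times S^2$, and put $\Psi^0=IV$.

There are data for $\Psi$ at $t=4$, supported in $\{2\le r\le6\}$, independent of $\epsilon,\lambda$, and linear and continuous in $V_0$, such that the following holds. For small $\lambda$ and all $\epsilon\le\lambda$, the solution of \eqref{scaled} exists in $\mathcal D$, and
\[
\norm{\Psi-\Psi^0}_{C^k((\mathcal R\cap\{\sigma\ge1/2\})\times S^2)}\lesssim\lambda ,
\]
with derivatives taken in $(\sigma,u,\omega)$. The statement is uniform on compact families of $V_0$.
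\end{lemma}

\begin{proof}
\textit{Data.} If $V_0$ is a spherical harmonic of degree $d$, let
\[
\Psi^{\rm lin}=\sum_{j=0}^d\frac{(d+j)!}{(d-j)!\,j!}\,r^{-j}I^{j+1}V_0,
\]
and extend the definition by linearity. Then $\mathcal L\Psi^{\rm lin}=0$ for $r>0$, where $\mathcal L=\partial_u\partial_v-r^{-2}\slashed\Delta$. We take the Cauchy data of $\Psi^{\rm lin}$ at $t=4$, multiplied by a cut-off equal to $1$ for $r\ge3$ and to $0$ for $r\le2$. The cut-off is $1$ on $\mathcal D$.

\textit{Energy estimate.} Since $u$ and $v$ are non-decreasing along future causal curves, $\mathcal D$ contains its causal past in $\{t\ge4\}$. Its time slices have the form $[r(t),\infty)\times S^2$. All our functions vanish for $u\le-1$. So only times $t\le R^2$ matter, and on each slice only a shell of width at most $9/4$, on which $r\sim t$.

Let $\norm\cdot_K$ be the $H^K$ norm of the slice for the product metric, with $K$ large. The energy inequality for $W/r$, commuted with translations and rotations, and the Poincar\'e inequality give
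\[
\norm{W(t)}_K+\norm{DW(t)}_K\lesssim\norm{DW(4)}_K+\int_4^t\norm{\mathcal LW}_K\,\dd t'.
\]
Let $\Psi^{\rm app}=\Psi^0+\Psi^{\rm lin}-IV_0$. Then $\Psi^{\rm app}=\Psi^0+O(1/t)$ and $D\Psi^{\rm app}=V\dd u+O(1/t)$. Since $\Psi^0-IV_0=O(\sigma)$, we obtain, in $H^K$,
\begin{gather*}
\mathcal L\Psi^{\rm app}=\frac\epsilon vB_\omega(V)+O(\epsilon t^{-2}\log t),\\
\frac\epsilon r\tilde F\Big(\frac\epsilon{\lambda r};\lambda\Psi^{\rm app},D\Psi^{\rm app}\Big)=\frac\epsilon vB_\omega(V)+O(\epsilon\lambda t^{-1}+\epsilon t^{-2}).
\end{gather*}
Take $W=\Psi-\Psi^{\rm app}$ and $E=\norm W_K+\norm{DW}_K$. Then $E(4)\lesssim\epsilon$, and as long as $E\le1$,
\[
E(t)\lesssim\epsilon+\int_4^t\frac\epsilon{t'}\big(E(t')+\lambda\big)\,\dd t'.
\]
As $\epsilon\log t\le2$, Gronwall's inequality gives $E\lesssim\lambda$, and the solution exists in $\mathcal D$. By Sobolev's inequality and the equation, all $\partial_t,\partial_r,\Omega$ derivatives of $W$ of order at most $K-2$ are $O(\lambda)$.

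\textit{Derivatives in $\sigma$.} For $\sigma\ge1/2$ we have $v\ge R^{1/2}$. So the coefficients $v/(\epsilon r^2)$, $v/r-1$, $\epsilon/(\lambda r)$, $\epsilon/v$ and $1/r$ are $O(\epsilon)$, together with their derivatives of any fixed order. The right hand side of \eqref{scaled} is therefore $B_\omega(V)+O(\lambda)$. Integrating in $u$ gives $\partial_\sigma(\Psi-\Psi^0)=O(\lambda)$, together with its $u,\omega$ derivatives.

Now apply $\partial_\sigma^j$ to \eqref{scaled}. On the right, $\partial_\sigma^{j+1}\Psi$ appears linearly with coefficient $O(\epsilon/v)$. By induction the other terms are $\partial_\sigma^jB_\omega(V)+O(\lambda)$. Integrating this linear ODE in $u$ completes the induction. Each step costs at most two of the $K$ derivatives.
\end{proof}

\subsection{Orbits of the reduced ODE}
Let $\omega_0$ be the direction in the hypothesis of Theorem \ref{A} or \ref{B}, and let $B=B_{\omega_0}$. The substitution $V=Y(\tau)/(S-s)$, $\tau=-\log(S-s)$, turns \eqref{ode} into
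\begin{equation}\label{ss}
\dot Y=B(Y)-Y.
\end{equation}

\begin{lemma}\label{orbits}
(a) Under the hypothesis of Theorem \ref{A}, the flow of \eqref{ss} has a non-empty compact invariant set $\Lambda$ with $0\notin\Lambda$.

(b) Let $\ell_\epsilon=(\dd u+\frac\epsilon R\dd v)|_{\omega_0}$. Under the hypothesis of Theorem \ref{B}, there are a sequence $\epsilon\to0$ and vectors $y_\epsilon\to y_0\ne0$ with $B_{\ell_\epsilon}(y_\epsilon)=y_\epsilon$. In particular $B(y_0)=y_0$.
\end{lemma}

\begin{proof}
(a) The function $1/\abs V$ is Lipschitz and has infimum $0$, so $\abs V\gtrsim1/(S-s)$. Thus $\abs Y\sim1$, and we take the forward limit set of $Y$.

(b) In case (ii) this is the implicit function theorem. In case (i) we use the argument of Kaplan and Yorke \cite{KY79}. For small $\epsilon$ we have $\abs{B_{\ell_\epsilon}(y)}\sim\abs y^2$. The map $y\mapsto B_{\ell_\epsilon}(y)/\abs{B_{\ell_\epsilon}(y)}$ of $S^{m-1}$ is even, so its degree is even. It is therefore not homotopic to the antipodal map, and so has a fixed point $y$. (For $m=1$ the map is constant.) Take $y_\epsilon=y/\abs{B_{\ell_\epsilon}(y)}$ and pass to a subsequence.
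\end{proof}

The next lemma needs no hyperbolicity. For $\gamma,T>0$ put
\[
w(\tau)=e^{-\gamma\min(\tau,T-\tau)},\qquad0\le\tau\le T.
\]

\begin{lemma}\label{green}
Let $\Lambda$ be a non-empty compact invariant set of \eqref{ss}. Let $\mathcal P$ be a finite dimensional normed space and $M:\Lambda\to\operatorname{End}\mathcal P$ a continuous map. Put $\theta=3/2$.

There are an orbit $Y$ in $\Lambda$, constants $\gamma\in(0,\frac1{10}]$ and $C$, and an unbounded set of \emph{admissible} times $T$, with the following property. For admissible $T$ there is a bounded linear map $\mathcal G:C([0,T];\mathcal P)\to\mathcal P$ such that
\[
\dot p=M(Y)p+g,\quad p(0)=\mathcal Gg\qquad\Longrightarrow\qquad
\sup_{[0,T]}\frac{\norm p}w\le C\sup_{[0,T]}\frac{\norm g}{w^\theta}.
\]
If $\Lambda$ is a point, this holds with $\theta=1$ and for all $T$.
\end{lemma}

\begin{proof}
Let $U(\tau,y)$ be the fundamental matrix of $\dot p=M(Y)p$ along the orbit $y_\tau$ starting at $y$. Choose an ergodic invariant probability measure on $\Lambda$. We use the Oseledets theorem with Pesin's tempered bounds \cite[Sections 3.4 and 4.3]{Arn98}. It provides exponents $\chi_j$ and, on an invariant set of full measure, projections $\pi_j(y)$ which sum to the identity and are intertwined by $U$. For every $\gamma>0$ it also provides a finite measurable function $K$ such that, for all $\tau\in\R$,
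\[
\norm{U(\tau,y)\pi_j(y)}\le K(y)e^{\chi_j\tau+\gamma\abs\tau/2},\qquad K(y_\tau)\le K(y)e^{\gamma\abs\tau/2}.
\]
Choose $\gamma\le1/10$ so that $\abs{\chi_j}\ge2\gamma$ whenever $\chi_j\ne0$. Choose $K_0$ so that $\{K\le K_0\}$ has positive measure. By Poincar\'e recurrence, some orbit $Y$ starts in this set and returns to it at arbitrarily large times $T$. These are the admissible times. For them, $K(Y(\tau))\le K_0w(\tau)^{-1/2}$ on $[0,T]$.

Let $\tau_j$ be $0$, $T/2$ or $T$ according as $\chi_j$ is negative, zero or positive. Set
\[
p(\tau)=\sum_j\int_{\tau_j}^\tau U(\tau-\tau',Y(\tau'))\,\pi_j(Y(\tau'))\,g(\tau')\,\dd\tau',\qquad\mathcal Gg=p(0).
\]
If $\norm g\le w^{3/2}$, the integrand is at most $K_0e^{\chi_j(\tau-\tau')+\gamma\abs{\tau-\tau'}/2}w(\tau')$. For $\chi_j\ne0$ use $w(\tau')\le w(\tau)e^{\gamma\abs{\tau-\tau'}}$. For $\chi_j=0$, the time $\tau'$ lies between $\tau$ and $T/2$, so $w(\tau')=w(\tau)e^{-\gamma\abs{\tau-\tau'}}$. In both cases the integrand is at most $K_0w(\tau)e^{-\gamma\abs{\tau-\tau'}/2}$, which proves the claim.

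If $\Lambda$ is a point, then $K$ is constant and the factor $w^{-1/2}$ is not needed.
\end{proof}

\subsection{A Goursat problem with complex radius}
In this subsection $F$ is entire. Fix $L\ge3$ and $N$. In \eqref{master} put $v=e^s/\mu$ and $r=v-u$, so that $v\partial_v=\partial_s$. For $s\ge0$ and $0\le u\le L$, the coefficients
\[
\frac1v=\mu e^{-s},\qquad\beta:=\frac vr=\frac1{1-u\mu e^{-s}},\qquad\frac1r=\frac\beta v
\]
are holomorphic in $\mu$ for $\abs\mu<1/L$. At $\mu=0$, equation \eqref{master} is exactly \eqref{red}.

For a polynomial $f=\sum f_\alpha(u)\omega^\alpha$ in $\omega\in\R^3$, put $\abs f_N=\sum_\alpha\sum_{j\le N}\frac1{j!}\sup_{[0,L]}\abs{\partial_u^jf_\alpha}$. Let $\mathcal H$ be the set of finite sums $f=\sum_{k\ge1}\epsilon^kf_k$ such that each $f_k$
\begin{itemize}
\item is a polynomial in $\omega$ of degree at most $2k-2$,
\item has smooth coefficients which vanish for $u\le1$,
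\item satisfies $\abs{f_k}_N\le1$.
\end{itemize}

\begin{lemma}\label{goursat}
There are $\mu_0=\mu_0(L)\in(0,\frac1{2L}]$ and $C=C(L,N,F)$ such that the following holds. Let $S\ge1$ and $f\in\mathcal H$, and let $\mu,\epsilon\in\CC$ satisfy $\abs\mu\le\mu_0$ and $\abs\epsilon\le1/(CS)$. Then \eqref{master} has a smooth solution on $[0,S]\times[0,L]\times S^2$ with
\[
\partial_u\psi|_{s=0}=f,\qquad\psi=0\ \text{ for }u\le1 .
\]
It is holomorphic in $(\epsilon,\mu)$. Its $C^{N+1}$ norm on $\{s\le1\}$ is $O(\epsilon)$, uniformly in $f$ and $\mu$. In the expansion $\partial_u\psi=\sum_{k\ge1}\epsilon^kV_k$, each $V_k(s)$ is a polynomial in $\omega$ of degree at most $2k-2$ with smooth coefficients, and
\begin{equation}\label{crude}
\abs{V_k(s)}_N\le(CS)^k,\qquad0\le s\le S.
\end{equation}
\end{lemma}

\begin{proof}
This is an argument of Cauchy--Kovalevskaya type in the angular variables. Let $\varrho=1+L-u+e^{-s}$. Consider the Banach algebra of power series $g=\sum g_\alpha(s,u)\omega^\alpha$, with $\partial_u^jg_\alpha$ continuous for $j\le N$, under the norm
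\[
\norm g=\sum_\alpha\sum_{j\le N}\frac1{j!}\sup_{s,u}e^{\abs\alpha\varrho}\abs{\partial_u^jg_\alpha}.
\]
We have $\norm{\omega_j}\le e^{L+2}$ and $\norm{1/v}\le\abs\mu$. If $\abs\mu\le1/(2L)$, then $\norm\beta\le4$.

We work in the closed ideal of series that vanish for $u\le1$. There $\partial_u$ commutes with $I$, and with $\tilde Ig=\int_0^se^{-s'}g\,\dd s'$. Now $\Omega_j\omega^\alpha$ is a combination of monomials of degree $\abs\alpha$, whose coefficients have absolute sum at most $\abs\alpha$. Also
\[
\abs\alpha\int_0^ue^{-\abs\alpha\varrho}\,\dd u'\le e^{-\abs\alpha\varrho},\qquad
\abs\alpha\int_0^se^{-s'}e^{-\abs\alpha\varrho}\,\dd s'\le e^{-\abs\alpha\varrho}.
\]
Hence $\Omega_jI$ and $\Omega_j\tilde I$ have norm at most $1$.

Take as unknowns $V=\partial_u\psi$ and $P=\partial_s\psi$. Let $G$ be the right hand side of \eqref{master}, with $\psi=IV$ and $\partial_v\psi=P/v$. We have to solve
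\[
V=f+\int_0^sG\,\dd s',\qquad P=IG.
\]
The Laplacian contributes
\[
\mu\sum_j\Omega_j\tilde I\big(\beta^2\,\Omega_jIV\big)\qquad\text{and}\qquad\sum_j\Omega_jI\big(v^{-1}\beta^2\,\Omega_jIV\big)
\]
to these two equations. Each has norm at most $48\abs\mu\norm V$. We fix $\mu_0=\min(\frac1{2L},\frac1{400})$, which does not depend on $N$.

The arguments $\psi$ and $D\psi$ of $\tilde F$ have norm $O(\norm V+\norm P)$, and $\tilde F$ vanishes to second order in them. So on a small ball of radius $a$, the non-linear terms have Lipschitz constant $O(Sa)$. For small $\epsilon$ we also have $\norm f\le\sum_k\abs\epsilon^ke^{(2k-2)(L+2)}\le2\abs\epsilon$. The contraction principle therefore applies on a ball of radius $c/S$, provided $\abs\epsilon\le1/(CS)$.

The fixed point is holomorphic in $(\epsilon,\mu)$, and Cauchy's estimate gives \eqref{crude}. The bound on the degree is preserved by the iteration. Indeed, $D$ raises the degree by at most one, and $\sum_i(2k_i-1)\le2\sum_ik_i-2$ when there are at least two factors.

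Since $\varrho\ge1$, all derivatives in $\omega$ are bounded for $\abs\omega\le2$. Read $\partial_uP=G$ as an ODE in $u$ for $P$, and $\partial_sV=G$ as an ODE in $s$ for $V$, and use smooth dependence on parameters. If $V$ has $j$ derivatives in $u$, then $\psi$ and $P$ have $j+1$, and hence so does $V$. If $\psi$ and $V$ have $j$ derivatives in $s$, then so does $P$, and hence $\psi$ and $V$ have $j+1$. Thus the solution is smooth. Started from the $N$ derivatives in $u$ that the norm controls, the second induction bounds the $C^{N+1}$ norm on $\{s\le1\}$ independently of $f$. This bound is $O(\epsilon)$ by the Schwarz lemma.
\end{proof}

The $V_k$ are determined recursively by linear equations which, by the proof, have unique polynomial solutions. In particular $V_k$ is independent of $S$ and depends on $f$ only through $f_1,\dots,f_k$.

\section{Blow-up results: real systems}\label{real}

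We prove Theorems \ref{A} and \ref{B} together, and call them cases A and B. Two of the tools are borrowed from the study of large data singularities. Similarity variables in a backward cone are used as in \cite{DS12}, and finitely many unstable modes are removed by a topological argument as in \cite{BK94,MZ97}.

\subsection{Set-up}
In case A let $\Lambda$ be the set of Lemma \ref{orbits}(a). In case B let $\Lambda=\{y_0\}$. Fix an integer
\begin{equation}\label{n}
n\ge2+2\max_\Lambda\abs{B'}.
\end{equation}
Let $\mathcal P$ be the space of $\R^m$-valued polynomials of degree at most $n$ in $\xi=(\xi_1,\xi')\in\R\times\R^2$. In this section $\norm\cdot$ is the norm of $H^{n+3}(\{\abs\xi\le2\})$. Apply Lemma \ref{green} to
\[
M(y)=B'(y)-1-\xi\cdot\nabla-\partial_1.
\]
This fixes $Y$ and $\gamma$, with $\theta=3/2$ in case A and $\theta=1$ in case B.

We use small parameters $\eta$, $\delta=\eta^2$, $\lambda\le\delta^2$ and $\epsilon\le\lambda$, chosen in this order. Implicit constants are independent of them and of $T$.
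\begin{itemize}
\item In case A, put $Y_*=Y$ and $T=\log(\delta\lambda R/4\epsilon)$. This $T$ is continuous in $\epsilon$ and tends to infinity as $\epsilon\to0$. We restrict $\epsilon$ to a sequence for which $T$ is admissible.
\item In case B, restrict $\epsilon$ to the sequence of Lemma \ref{orbits}(b), put $Y_*=y_\epsilon$, and let $T$ be arbitrary. We may assume $\abs{y_\epsilon-y_0}\le\delta$.
\end{itemize}

\subsection{Similarity variables}
Let $\delta z\in\R^2$ be the stereographic coordinate centred at $\omega_0$. Then $\slashed\Delta=h^2\Delta_z$ with $h=(1+\delta^2\abs z^2)/(2\delta)$. Define
\[
\rho=1-\sigma-u,\qquad\tau=-\log(4\rho),\qquad\xi=\frac{(\sigma-1-u,\,z)}\rho,\qquad\nu=\frac hr\sqrt{\frac v\epsilon}.
\]
We work in the truncated cone $\mathcal C=\{0\le\tau\le T,\ \abs\xi\le2\}$. Its base is $\{\tau=0\}$, where $\sigma=\frac34-u$, $\xi=(-1-8u,4z)$ and $-\frac38\le u\le\frac18$. So the base lies in $\mathcal D\cap\{\sigma\ge1/2\}$.

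In $\mathcal C$ we have
\begin{equation}\label{v}
v=R\exp\Big(\frac{\rho(\xi_1-1)}{2\epsilon}\Big)\ge R^{5/8},\qquad u=-\frac{\rho(1+\xi_1)}2 .
\end{equation}
Each $\xi$ derivative of a power of $v$ or $r$ costs at most a factor $C/\epsilon$. Hence, for small $\epsilon$,
\begin{equation}\label{tiny}
\nu,\quad\sqrt{\epsilon/v},\quad\frac1{\delta\epsilon v},\quad\frac1{\delta\epsilon r}\qquad\text{have $C^{n+4}_\xi$ norm at most }R^{-1/4}.
\end{equation}
With $x_1=\rho\xi_1$, the principal part of \eqref{scaled} is $\partial_\rho^2-\partial_{x_1}^2-\nu^2\Delta_z$. Its propagation speed is at most $1$. So the slices of $\mathcal C$ are spacelike, and $\mathcal C$ lies in the domain of dependence of its base.

Put $\Psi_*=\int_0^\tau Y_*\,\dd\tau'$, so that $\partial_u\Psi_*=\partial_\sigma\Psi_*=Y_*/\rho$. Let $\Phi=\Psi-\Psi_*$ and $b=\sqrt{1+\delta^2}$. Our unknown is
\[
Z=(Z_1,Z_2,Z_3,Z_4)=\big(\rho\,\partial_u\Phi,\ \ \delta\rho\,\partial_\sigma\Phi,\ \ b\nu\rho\,\nabla_z\Phi,\ \ \delta\rho^{1/2}\Phi\big).
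\]
Let $\mathcal E=\partial_\tau+\xi\cdot\nabla$. Then $\rho\partial_\sigma=\mathcal E+\partial_1$, $\rho\partial_u=\mathcal E-\partial_1$ and $\rho\nabla_z=\nabla'$, the gradient in $\xi'$. Equation \eqref{scaled} reads $\rho^2\partial_\sigma\partial_u\Phi=\nu^2\Delta_{\xi'}\Phi+H$, where
\[
H=\frac vr\tilde F(\zeta;\lambda\rho\Psi,\rho D\Psi)-\dot Y_*-Y_*,\qquad\zeta=\frac\epsilon{\lambda r\rho}.
\]
Differentiate $Z_1,\dots,Z_4$ along $\partial_\sigma$, $\partial_u$, $b^{-2}(\partial_u+\delta^2\partial_\sigma)$ and $\partial_u$ respectively. Using $\partial_u\log\nu=1/r$ and $\epsilon\,\partial_\sigma\log\nu=-\frac12-u/r$, we get
\begin{equation}\label{system}
\begin{aligned}
(\mathcal E+\partial_1+1)Z_1-\tfrac\nu b\nabla'\cdot Z_3&=H-\tfrac1b\nabla'\nu\cdot Z_3,\\
(\mathcal E-\partial_1+1)Z_2-\delta\tfrac\nu b\nabla'\cdot Z_3&=\delta\big(H-\tfrac1b\nabla'\nu\cdot Z_3\big),\\
\big(\mathcal E-\tfrac{1-\delta^2}{b^2}\partial_1+1+\kappa\big)Z_3-\tfrac\nu b\nabla'(Z_1+\delta Z_2)&=\tfrac\rho{b^2r}\big(1-\tfrac{\delta^2u}\epsilon\big)Z_3,\\
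(\mathcal E-\partial_1+\tfrac12)Z_4&=\delta\rho^{1/2}Z_1 .
\end{aligned}
\end{equation}
Here $\kappa=\delta^2\rho/(2\epsilon b^2)$ may be large, but it is non-negative and independent of $\xi$. The system is symmetric hyperbolic. We write its right hand side as
\[
\big(B'(Y)Z_1,\ \delta B'(Y)Z_1,\ 0,\ 0\big)+\mathcal N .
\]

\subsection{Initial data}

\begin{lemma}\label{data}
There is a continuous family of smooth data for $\Psi$, indexed by $\{a\in\mathcal P:\norm a\le\eta\}$, independent of $\epsilon,\lambda$ and supported in $\{2\le r\le6\}$, such that the solution exists in $\mathcal D$ and
\[
\norm{Z(0)-(a,0,0,0)}\lesssim\eta^2 .
\]
\end{lemma}

\begin{proof}
Let $\Theta_\sigma$ be the flow of $B$. The orbit $Y$ is defined for all $\tau$, so $\Theta_\sigma(4Y(0))$ exists for all $\sigma\le0$. For small $\eta$ we can therefore define
\[
U^a(u,z)=\Theta_{u-3/4}\big(4Y(0)+4a(-1-8u,4z)\big),\qquad-1\le u\le\tfrac12,\quad\abs z\le1 .
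\]
Let $0\le\chi\le1$ be a cut-off supported in the interior of this set, with $\chi=1$ on $[-\frac38,\frac18]\times\{\abs z\le\frac12\}$. By homogeneity, $\Theta_\sigma(\chi U^a)=\chi\,\Theta_{\chi\sigma}(U^a)$. This exists on $\mathcal R$, and on the base of $\mathcal C$ it equals $4(Y(0)+a)$.

On the support of $\chi$, the coefficients of $B_\omega-B$ are $O(\delta)$, with all their $z$ derivatives. So the solution of $\partial_\sigma V=B_\omega(V)$ with initial value $\chi U^a$ also exists on $\mathcal R\times S^2$. For $\abs z\le1$ it differs from $\Theta_\sigma(\chi U^a)$ by $O(\delta)$ in $C^{n+4}_{\sigma,u,z}$. Both facts remain true if $\chi U^a$ is replaced by its projection $V_0^a$ to spherical harmonics of degree at most $l$, with $l$ large depending on $\delta$.

Apply Lemma \ref{approx} to the compact family $V_0^a$, and take $\lambda$ so small that its error is at most $\delta$ in $C^{n+4}_{\sigma,u,z}$. On the base we then have $\frac14\partial_u\Psi=Y(0)+a+O(\delta)$, while $\Psi$, $\partial_\sigma\Psi$ and $\nabla_z\Psi$ are $O(1)$. The claim follows from the definition of $Z$ and \eqref{tiny}.
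\end{proof}

\subsection{Estimates in the cone}

\begin{lemma}[Non-linear part]\label{errors}
If $\tau\le T$ and $\norm{Z(\tau)}\le2\eta w(\tau)$, then $\norm{\mathcal N}+R^{-1/4}\norm Z\lesssim\eta^2w^\theta$ at time $\tau$.
\end{lemma}

\begin{proof}
Since $\gamma\le1/10$, both $\rho^{1/2}$ and $e^{\tau-T}$ are at most $w^\theta$. In case A we have $T\le2\log R$, so $w\ge R^{-1/10}$ and $R^{-1/4}\le\delta w^{3/2}$. In case B we only use $R^{-1/4}\le\delta$. Together with \eqref{tiny}, this bounds $R^{-1/4}\norm Z$ and all terms of $\mathcal N$ except those containing $H-B'(Y)Z_1$.

For this remaining term, note that $\rho\Psi=\rho\Psi_*+\rho^{1/2}Z_4/\delta$. So $\norm{\rho\Psi}\lesssim\rho^{1/2}/\delta$ and $\norm{\lambda\rho\Psi}\lesssim\delta\rho^{1/2}$. Next,
\begin{equation}\label{DPsi}
\rho D\Psi=(Y_*+Z_1)\,\dd u+\frac\epsilon v\Big(Y_*+\frac{Z_2}\delta\Big)\dd v+\sqrt{\frac\epsilon v}\,\frac{Z_3}b-\frac{\rho\Psi}r\,\dd r,
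\end{equation}
where $Z_3$ is read as a covector in the orthonormal frame attached to $z$. This frame and $\dd u,\dd v,\dd r$ are smooth functions of $\delta z=\delta\rho\xi'$. They differ from their values at $\omega_0$ by $O(\delta\rho)$.

\textit{Case A.} If $\rho\le\epsilon$, then $R/r$ is bounded in $C^{n+4}_\xi$ by \eqref{v}, and $\zeta=\delta e^{\tau-T}R/r$. If $\rho\ge\epsilon$, then $\norm\zeta\le\norm{1/(\epsilon r)}$. Hence $\norm\zeta\lesssim\delta e^{\tau-T}+R^{-1/4}$ in all cases. Since $\dot Y+Y=B(Y)$,
\[
H=B(Y+Z_1)-B(Y)+O\big(\delta\rho^{1/2}+\delta e^{\tau-T}+R^{-1/4}\big)=B'(Y)Z_1+O(\eta^2w^{3/2}).
\]

\textit{Case B.} Now $\tilde F=F_2$ does not depend on $\zeta$. By \eqref{v} and \eqref{tiny}, both $v/r-1=u/r$ and $\epsilon/v-\epsilon/R$ are $O(\rho R^{-1/4})$. So
\[
\rho D\Psi=y_\epsilon\ell_\epsilon+Z_1\,\dd u|_{\omega_0}+O\big(\delta\rho^{1/2}+\delta\norm Z\big).
\]
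The constant terms in $H$ cancel exactly, because $B_{\ell_\epsilon}(y_\epsilon)=y_\epsilon$. Therefore
\[
H=B'(y_0)Z_1+O\big(\norm Z^2+\delta\norm Z+\delta\rho^{1/2}\big)=B'(y_0)Z_1+O(\eta^2w).\qedhere
\]
\end{proof}

Let $\Pi$ denote the Taylor polynomial of degree $n$ at $\xi=0$. Put
\[
p=\Pi Z_1,\qquad g=\dot p-M(Y)p .
\]
The next lemma says that $p$ is the only part of $Z$ that can be unstable.

\begin{lemma}[Linear part]\label{apriori}
Take the data of Lemma \ref{data}, and suppose that $\norm Z\le2\eta w$ on $[0,\tau_0]\subset[0,T]$. Then on $[0,\tau_0]$,
\[
\norm g\lesssim\eta^2w^\theta,\qquad\norm{Z-(p,0,0,0)}\lesssim\eta^2w .
\]
\end{lemma}

\begin{proof}
Let $[Z]^2=\sum_{n+1\le\abs\alpha\le n+3}\norm{\partial^\alpha Z}_{L^2}^2$. By Sobolev's inequality and Taylor's formula,
\begin{equation}\label{taylor}
\norm{Z-\Pi Z}+\norm{\Pi\partial_1Z-\partial_1\Pi Z}\lesssim[Z].
\end{equation}

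Apply $\partial^\alpha$ to \eqref{system}, multiply by $\partial^\alpha Z$ and integrate over the ball. The boundary term has the good sign, because $\xi\cdot\nabla$ has outward speed $2$, while the other first order terms have speed at most $1+O(\nu)$. The operator $\xi\cdot\nabla$ also gives the damping $(\abs\alpha-\frac32)\norm{\partial^\alpha Z}^2_{L^2}$. The terms $\kappa$ and $B'(Y)$ commute with $\partial^\alpha$, and $\kappa\ge0$. Terms with derivatives of $\nu$ are $O(R^{-1/4}\norm Z[Z])$. By \eqref{n} and Lemma \ref{errors},
\[
\frac12\frac{\dd}{\dd\tau}[Z]^2\le-[Z]^2+C\eta^2w^\theta[Z].
\]
As $a$ has degree at most $n$, we have $[Z(0)]\lesssim\eta^2$. Since $\abs{\dot w}\le w/10$, it follows that $[Z]\lesssim\eta^2w^\theta$.

Now apply $\Pi$ to \eqref{system}; it commutes with $\xi\cdot\nabla$. By \eqref{taylor} and Lemma \ref{errors}, the first equation gives the bound on $g$. For $i=2,3,4$ we get
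\[
(\mathcal E+c_i\partial_1+\kappa_i(\tau))\,\Pi Z_i=O(\eta^2w),\qquad\abs{c_i}\le1,\quad\kappa_i\ge\tfrac12 .
\]
The evolution defined by $\mathcal E+c\,\partial_1$ is composition with $\xi\mapsto e^{-\tau}\xi-c(1-e^{-\tau})(1,0,0)$. It is uniformly bounded on polynomials of degree at most $n$. Since $\norm{\Pi Z_i(0)}\lesssim\eta^2$, we obtain $\norm{\Pi Z_i}\lesssim\eta^2w$.
\end{proof}

\subsection{Choice of the data}

\begin{prop}\label{shoot}
There is $a$ with $\norm a\le\eta$ for which the solution exists in $\mathcal C$ and $\norm Z\le\eta w$ on $[0,T]$.
\end{prop}

\begin{proof}
Let $m^a(\tau)=\sup_{[0,\tau]}\norm{Z^a}/(\eta w)$, with $m^a(\tau)=\infty$ if the solution does not reach $\tau$. Put
\[
\tilde g^a=\max\big(0,\min(1,2-m^a)\big)\,g^a,
\]
which is understood to be $0$ where $m^a\ge2$. A solution can only break down after $m^a$ has exceeded $2$. So, by continuous dependence, $a\mapsto\tilde g^a$ is continuous into $C([0,T];\mathcal P)$. By Lemma \ref{apriori}, $\norm{\tilde g^a}\lesssim\eta^2w^\theta$.

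By Lemmas \ref{green} and \ref{data}, the continuous map
\[
a\longmapsto a-p^a(0)+\mathcal G\tilde g^a
\]
takes values of size $O(\eta^2)$. For small $\eta$ it sends the ball $\norm a\le\eta$ to itself, and Brouwer's theorem gives a fixed point. At the fixed point $p(0)=\mathcal G\tilde g$, and in particular $\norm{Z(0)}\lesssim\eta^2$.

As long as $m^a\le1$ we have $g=\tilde g$. Lemma \ref{green} then gives $\norm p\lesssim\eta^2w$, and Lemma \ref{apriori} gives $\norm Z\le C\eta^2w\le\eta w/2$. By continuity, $m^a\le1$ on all of $[0,T]$.
\end{proof}

Let $\mathcal K$ be the set of data for $\phi/\epsilon$ which correspond, under \eqref{scaling}, to the family of Lemma \ref{data}. It is compact, independent of $\epsilon$, and supported in $\{r\le6\lambda\}$. If the Cauchy problem has a smooth solution for all times less than $R^2$, then by uniqueness this solution agrees with ours in $\mathcal C$. Otherwise $\abs\phi+\abs{\dd\phi}$ becomes unbounded before time $R^2$, and there is nothing more to prove.

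\begin{proof}[Proof of Theorem \ref{A}]
Take $a$ from Proposition \ref{shoot}, and look at the point $\tau=T$, $\xi=0$. There $\abs{\dd\phi}=\zeta\abs{\rho D\Psi}$ and $\zeta=\delta R/r\ge\delta/2$. By \eqref{DPsi}, $\abs{\rho D\Psi}\gtrsim\min_\Lambda\abs y>0$ for small $\eta$. So $\abs{\dd\phi}\ge c$, with $c$ independent of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $\epsilon$ and let $T\to\infty$. The parameters given by Proposition \ref{shoot} have a limit point $a$. By continuous dependence, $\norm{Z^a}\le\eta e^{-\gamma\tau}$ for as long as $Z^a$ exists, and therefore for all $\tau\ge0$. By \eqref{DPsi}, throughout the cone,
\begin{equation}\label{profile}
\dd\phi=\frac\epsilon{\lambda r\rho}\big(y_\epsilon\ell_\epsilon+O(\rho^\gamma)\big).
\end{equation}
This is unbounded at the vertex $u=0$, $v=R$, $\omega=\omega_0$.

For the last claim, fix $\omega$. Condition (i) holds whenever the resultant of the $m$ components of $B_\omega$ is non-zero. The resultant is a polynomial in the coefficients of $F_2$, and it does not vanish for the system $\Box\phi_i=(\partial_t\phi_i)^2$.
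\end{proof}

\section{Blow-up results: holomorphic systems}\label{complex}

Analytic dependence on the data has been used to find unbounded complex solutions of parabolic equations \cite{Stu18,JLT21}. Here the decisive complex variable is the inverse radius $\mu$.

Fix $L\ge3$, let $\mu_0$ be as in Lemma \ref{goursat}, and put $J=[\mu_0/4,\mu_0/3]$. We recall the two constants theorem \cite[Section 4.3]{Ran95}. Suppose that $G$ is holomorphic on $\abs\mu<\mu_0$, with $\abs G\le M_1$ on the disc and $\abs G\le M_2$ on $J$. Then
\begin{equation}\label{two}
\abs{G(\mu)}\le M_1^{1-\vartheta(\mu)}M_2^{\vartheta(\mu)}.
\end{equation}
Here $\vartheta$ is the harmonic measure of $J$ in the slit disc. It is continuous and positive in the open disc.

\subsection{From the Goursat problem to the Cauchy problem}
Assume small data global existence. Let $N$ be given by Definition \ref{def} for the ball of radius $L+4/\mu_0$. For part (ii) we use Definition \ref{def}(c) with $c=1$.

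Let $f\in\mathcal H$ and $\mu\in J$. Then $\phi=\psi/r$, with $\psi$ from Lemma \ref{goursat}, is a true solution of \eqref{eq} on
\[
\{0\le u\le L,\quad1/\mu\le v\le e^S/\mu\},
\]
and it extends by zero to $u\le0$. The slice $t=t_0:=L+1/\mu$ crosses this shell where $s=\log(1+\mu(L-u))\in[0,1]$.

Use the solution with $S=1$. Multiply it by a cut-off in $u$ which equals $1$ for $u\le L-1$ and vanishes near $u=L$, and take Cauchy data at $t_0$. These data are smooth, supported in the ball above, holomorphic in $\epsilon$ and continuous in $\mu$. Their $C^N$ norm is $O(\epsilon)$. So there is $\epsilon_1>0$, independent of $f$, $\mu$ and $S$, such that they give a global solution $\phi$ for all complex $\abs\epsilon\le\epsilon_1$.

By uniqueness, this solution agrees with $\psi/r$ on $\{t\ge t_0,\ u\le L-1,\ s\le S\}$ when $\epsilon$ is small depending on $S$. Hence, for $s\ge1$ and $0\le u\le L-1$, the $V_k$ are the Taylor coefficients in $\epsilon$ of $\partial_u(r\phi)$. Cauchy's estimate gives
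\begin{equation}\label{good}
\abs{V_k}\le\epsilon_1^{-k}\sup_{\abs\epsilon\le\epsilon_1}\abs{\partial_u(r\phi)},\qquad\mu\in J.
\end{equation}
Below, $\abs\cdot_\infty$ is the supremum over $0\le u\le L-1$ and $\omega\in S^2$.

\subsection{The weak null condition}

\begin{proof}[Proof of Theorem \ref{C}(i)]
Take $f=\epsilon f_1(u)\in\mathcal H$. At $\mu=0$ the equation is \eqref{red}, which is homogeneous. So at $\mu=0$ we have $V_k(s)=s^{k-1}c_k(u,\omega)$, where $\sum_ks^{k-1}c_k$ is the Taylor series of the solution with initial value $f_1$.

Fix $S\ge1$. By compactness of the parameter set, \eqref{good} gives $\abs{V_k(S)}_\infty\le M_S\epsilon_1^{-k}$ on $J$, for some finite $M_S$. Combine this with \eqref{crude} and \eqref{two} at $\mu=0$, and write $\vartheta=\vartheta(0)$:
\[
S^{k-1}\abs{c_k}_\infty\le(CS)^{k(1-\vartheta)}\big(M_S\epsilon_1^{-k}\big)^\vartheta .
\]
Taking $k$-th roots removes $M_S$ in the limit:
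\[
\limsup_{k\to\infty}\abs{c_k}_\infty^{1/k}\le C^{1-\vartheta}(\epsilon_1S)^{-\vartheta}.
\]
The left hand side does not depend on $S$, so it is zero. The series therefore converges for all $s\in\CC$, and by the identity theorem it solves \eqref{red}.

In \eqref{red} the direction $\omega$ is only a parameter, and the solution at $u$ depends only on the initial value at $u'\le u$. After translating $u$ and scaling the amplitude, every initial value is covered on any bounded interval by taking $L$ large. The solution is smooth in $(u,\omega)$, since its derivatives obey linear equations.
\end{proof}

\subsection{The growth bound}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
Fix $S\ge1$. Let $A\ge1$ be the least constant such that
\[
\abs{V_k(s)}_\infty\le e^sA^k\qquad\text{for all }k\ge1,\ \ 0\le s\le S,\ \ f\in\mathcal H,\ \ \abs\mu\le\mu_0 .
\]
It is finite by \eqref{crude}. Let $A'\ge1$ be the corresponding constant for the smaller disc $\abs\mu\le\mu_0/e$. We prove two inequalities between them, with constants independent of $S$.

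First, stability gives $\abs{\partial_u(r\phi)}\lesssim r\lesssim e^s$ for $\mu\in J$. So $\abs{V_k(s)}_\infty\le e^sC^k$ on $J$, by \eqref{good} for $s\ge1$ and by \eqref{crude} for $s\le1$. Let $\vartheta_0>0$ be the minimum of $\vartheta$ on the smaller disc. Then \eqref{two} gives
\[
A'\le CA^{1-\vartheta_0}.
\]

Second, the equation is unchanged under $(s,\mu)\mapsto(s-1,\mu/e)$. So we may restart the evolution at $s=1$. By Lemma \ref{goursat}, every truncation of $\sum_k(\epsilon/C)^kV_k(1)$ belongs to $\mathcal H$. Hence $\abs{V_k(s)}_\infty\le e^{s-1}(CA')^k$ for $1\le s\le S$ and $\abs\mu\le\mu_0$. Together with \eqref{crude} for $s\le1$, this gives
\[
A\le CA'.
\]

The two inequalities imply $A\le A_0:=C^{2/\vartheta_0}$ for every $S$. Now take $\mu=0$, $f=\epsilon f_1(u)$ and $s=k$. Then $\abs{c_k}_\infty\le(eA_0)^kk^{1-k}\le(eA_0)^k/(k-1)!$, and so
\[
\abs{\partial_u\Psi(s)}\le\sum_{k\ge1}\epsilon^ks^{k-1}\abs{c_k}_\infty\le eA_0\,\epsilon\,\exp(eA_0\epsilon s).
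\]
This is \eqref{growth}. For the ODE \eqref{ode}, apply it with $f_1$ equal to a fixed bump function times an arbitrary unit vector.
\end{proof}

\section{Limits of the converse}\label{examples}

\subsection{A null form that prevents blow-up}
Theorem \ref{C}(i) is false for real fields. The example uses Nirenberg's exponential substitution.

\begin{prop}
The scalar equation
\[
\Box\phi=\phi^2-(\partial_t\phi)^2+\abs{\nabla\phi}^2
\]
violates the weak null condition. It has small data global existence for real data, but not for complex data. (For complex $\phi$ the last term means $\sum_j(\partial_j\phi)^2$.)
\end{prop}

\begin{proof}
The reduced equation is $\partial_s\partial_u\Psi=\Psi^2$. Take a non-negative initial value which is at least $\epsilon$ on $[0,1]$. On that interval $\Psi\ge\epsilon+\int_0^s\int_0^u\Psi^2$. Since $\sum_{j=0}^k(j+1)(k-j+1)=\binom{k+3}3$, induction on $K$ gives
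\[
\Psi\ge\epsilon\sum_{k\le K}(k+1)(\epsilon su/6)^k .
\]
So there is no solution beyond $s=6/\epsilon$. The statement about complex data follows from Theorem \ref{C}.

For real data put $W=e^\phi$. Then $\Box W=W\log^2W\ge0$. For small data, the free part of $W$ lies in $[\frac12,2]$. Kirchhoff's formula gives $W\ge\frac12$. It also shows that $M(t)=\max(3,\sup W(t))$ satisfies
\[
M(t)\le3+\int_0^t(t-t')\,M\log^2M\,\dd t' .
\]
Hence $M\le\bar M$, where $\bar M''=\bar M\log^2\bar M$, $\bar M(0)=4$ and $\bar M'(0)=0$. This function is global, because its first integral gives $\bar M'\le\bar M\log\bar M$. Thus $W$ is bounded above and away from zero on bounded time intervals. Its non-linearity contains no derivatives, so $W$ stays smooth.
\end{proof}

\subsection{Cubic terms that arrest a fast blow-up}
The growth in Theorem \ref{A} occurs in a region $\{r\ge t+r_0\}$, whatever the cubic terms are. At faster rates the cubic terms can matter. Consider
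\begin{equation}\label{fast}
\Box\phi_1=0,\qquad\Box\phi_2=\partial_t\phi_1\partial_t\phi_3-(\partial_t\phi_2)^3,\qquad\Box\phi_3=(\partial_t\phi_2)^2-(\partial_t\phi_3)^3 .
\end{equation}
Its reduced ODE has the solution $V=\big(4,\ 24(S-s)^{-2},\ 48(S-s)^{-3}\big)$.

\begin{prop}
Fix $r_0>0$. Take real, smooth, spherically symmetric data for \eqref{fast}, supported in the unit ball, with small $C^1$ norm $\epsilon$. Then the solution exists in all of $\{t\ge0,\ r\ge t+r_0\}$, and there $\abs\phi+\abs{\dd\phi}\lesssim\epsilon^{2/9}$.
\end{prop}

\begin{proof}
Consider first a spherically symmetric scalar solution of $\Box\phi=f-(\partial_t\phi)^3$ in this region, vanishing for $r\ge t+1$. Suppose that $\abs f$ and the data are bounded by $a^3$, with $a$ small. Put $X=\partial_u\psi/2r$ and $\bar X=\partial_v\psi/2r$, so that $\partial_t\phi=X+\bar X$.

As long as $\abs{\partial_t\phi}\le5a$, integration over a bounded interval of $u$ gives $\abs{\bar X}\le Ca^3\le a$. Then
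\[
\partial_vX=-X/r+\tfrac12\big(f-(X+\bar X)^3\big)
\]
has the sign opposite to $X$ whenever $\abs X=3a$. So $\abs X\le3a$ and $\abs{\partial_t\phi}\le4a$, which closes the bootstrap. It follows that $\abs\phi+\abs{\dd\phi}\lesssim a$.

For \eqref{fast}, the free wave satisfies $\abs{\phi_1}+\abs{\dd\phi_1}\lesssim\epsilon$. As long as $\abs{\partial_t\phi_3}\le1$, apply the above to $\phi_2$ with $a^3=C\epsilon$, and then to $\phi_3$ with $a^3=C\epsilon^{2/3}$. This improves the assumption on $\phi_3$ and proves the claim.
\end{proof}

We do not know whether the vacuum of \eqref{fast} is stable without symmetry and in the whole spacetime.

\begin{thebibliography}{KWYY26}
\bibitem[Ali99]{Ali99} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999), 97--127.
\bibitem[Ali06]{Ali06} S. Alinhac, \emph{Semilinear hyperbolic systems with blowup at infinity}, Indiana Univ. Math. J. 55 (2006), 1209--1232.
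\bibitem[Arn98]{Arn98} L. Arnold, \emph{Random Dynamical Systems}, Springer, 1998.
\bibitem[BK94]{BK94} J. Bricmont and A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994), 539--575.
\bibitem[Chr86]{Chr86} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986), 267--282.
\bibitem[Chr07]{Chr07} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, EMS, 2007.
\bibitem[dPGM26]{dPGM26} M. del Pino, O. Gough and M. Musso, \emph{Stable blow-up on a sphere for a quadratic-derivative nonlinear wave equation}, arXiv:2606.22282.
\bibitem[DS12]{DS12} R. Donninger and B. Sch\"orkhuber, \emph{Stable self-similar blow up for energy subcritical wave equations}, Dyn. Partial Differ. Equ. 9 (2012), 63--87.
\bibitem[GLM25]{GLM25} T. Ghoul, J. Liu and N. Masmoudi, \emph{Blow-up of the one-dimensional wave equation with quadratic spatial derivative nonlinearity}, arXiv:2501.07887.
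\bibitem[Gou25]{Gou25} O. Gough, \emph{Stable Type I blow-up for the one-dimensional wave equation with time-derivative nonlinearity}, arXiv:2510.14815.
\bibitem[H\"or97]{Hor97} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem[JLT21]{JLT21} J. Jaquette, J.-P. Lessard and A. Takayasu, \emph{Singularities and heteroclinic connections in complex-valued evolutionary equations with a quadratic nonlinearity}, arXiv:2109.00159.
\bibitem[Joh81]{Joh81} F. John, \emph{Blow-up for quasi-linear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.
\bibitem[Joh87]{Joh87} F. John, \emph{Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data}, Comm. Pure Appl. Math. 40 (1987), 79--109.
\bibitem[Kad23]{Kad23} I. Kadar, \emph{Small data non-linear wave equation numerology: The role of asymptotics}, arXiv:2302.07312.
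\bibitem[KY79]{KY79} J. L. Kaplan and J. A. Yorke, \emph{Nonassociative, real algebras and quadratic differential equations}, Nonlinear Anal. 3 (1979), 49--51.
\bibitem[KMS15]{KMS15} S. Katayama, T. Matoba and H. Sunagawa, \emph{Semilinear hyperbolic systems violating the null condition}, Math. Ann. 361 (2015), 275--312; arXiv:1206.0066.
\bibitem[Kei18]{Kei18} J. Keir, \emph{The weak null condition and global existence using the $p$-weighted energy method}, arXiv:1808.09982.
\bibitem[Kei19]{Kei19} J. Keir, \emph{Global existence for systems of nonlinear wave equations with bounded, stable asymptotic systems}, arXiv:1906.01649.
\bibitem[Kla86]{Kla86} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23 (1986), 293--326.
\bibitem[KWYY26]{KWYY26} S. Klainerman, Q. Wang, S. Yang and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.
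\bibitem[LR03]{LR03} H. Lindblad and I. Rodnianski, \emph{The weak null condition for Einstein's equations}, C. R. Math. Acad. Sci. Paris 336 (2003), 901--906.
\bibitem[LiR25]{LiR25} J. Liu and F. Raees, \emph{Stable self-similar blow-up in nonlinear wave equations with quadratic time-derivative nonlinearities}, arXiv:2511.13504.
\bibitem[MZ97]{MZ97} F. Merle and H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997), 143--195.
\bibitem[Ran95]{Ran95} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem[Sid83]{Sid83} T. C. Sideris, \emph{Global behavior of solutions to nonlinear wave equations in three dimensions}, Comm. Partial Differential Equations 8 (1983), 1291--1323.
\bibitem[Spe20]{Spe20} J. Speck, \emph{Stable ODE-type blowup for some quasilinear wave equations with derivative-quadratic nonlinearities}, Anal. PDE 13 (2020), 93--146.
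\bibitem[Stu18]{Stu18} H. Stuke, \emph{Complex time blow-up of the nonlinear heat equation}, arXiv:1812.10707.
\bibitem[Yu22]{Yu22} D. Yu, \emph{Nontrivial global solutions to some quasilinear wave equations in three space dimensions}, arXiv:2204.12870.
\end{thebibliography}

\end{document}
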